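\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\T}{\mathbb T}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}

\title{Tree uniqueness and optimal mixing of Gibbs samplers\\ for arbitrary spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that uniqueness on the regular tree implies optimal mixing on locally tree-like graphs, without monotonicity and for any number of spins. Take a finite spin system with a unique Gibbs measure on the $d$-regular tree. Exclude the borderline case $(d-1)\theta=1$, where $\theta$ is the second eigenvalue of the associated Markov chain, and allow hard constraints under standard feasibility conditions. Then on every $d$-regular graph on $n$ vertices whose girth exceeds a constant, the Gibbs sampler satisfies a uniform log-Sobolev inequality and mixes in $O(n\log n)$ steps. The same bounds hold on random regular graphs.

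For graphs of large girth this proves the conjectured bound $q\ge d+2$ for proper colorings, and it gives optimal mixing of the ferromagnetic and antiferromagnetic Potts models in the interior of their uniqueness regions. Unlike spectral independence, the proof needs no correlation bounds under general pinnings.
\end{abstract}

\section{Introduction}

The Gibbs sampler is expected to converge quickly when the equilibrium measure has no long-range dependence. On sparse random graphs the relevant notion of dependence should be that of a tree. Mossel and Sly \cite{MS} confirmed this for the ferromagnetic Ising model: if $(d-1)\tanh\beta<1$, the mixing time is $O(n\log n)$ on all graphs of maximum degree $d$. Their proof uses censoring, which is available only for monotone systems. They singled out the passage from spatial to temporal mixing without monotonicity as a major open problem, and they also asked about log-Sobolev constants.

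For two-spin systems these questions were settled by spectral independence \cite{ALO,CLV}. That method requires correlation bounds which survive the pinning of an arbitrary set of spins. With three or more spins this is more than uniqueness provides. Blanca, Gheissari, Park and Zhang \cite{BGPZ} give ferromagnetic Potts models in the uniqueness region for which spectral independence fails on trees and on random regular graphs.

Multi-spin systems have therefore been treated one at a time. Chen, Liu, Mani and Moitra \cite{CLMM} proved strong spatial mixing on trees for colorings with $q\ge d+3$ colors, and deduced $O(n\log n)$ mixing on graphs of large girth. For colorings on graphs of girth five and on general graphs, with more colors, see \cite{CL,Yang}. For the ferromagnetic Potts model on random regular graphs, \cite{BGPZ} obtains mixing time $n\operatorname{polylog}n$ throughout uniqueness, by way of the random-cluster representation. We know of no earlier result which derives a polynomial mixing bound from tree uniqueness for general spin systems.

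In this paper we prove such a result, with the optimal bound. Our contributions are the following.
\begin{itemize}
\item Tree uniqueness implies a uniform log-Sobolev inequality and $O(n\log n)$ mixing on all regular graphs of large constant girth. Apart from mild conditions on hard constraints and the exclusion of a borderline case, the spin system is arbitrary.
\item For colorings of graphs of large girth we reach $q=d+2$, the smallest value at which the Gibbs sampler is always irreducible. With updates of bounded blocks we reach the uniqueness threshold $q=d+1$.
\item We give a criterion for the log-Sobolev inequality which applies on any graph and involves neither monotonicity nor pinning.
\end{itemize}
A hypothesis on the graph cannot be avoided at this level of generality, since Sly \cite{Sly} found spin systems with uniqueness on the $d$-regular tree but not on all $d$-regular graphs. We do not prove the coloring conjecture for graphs with many short cycles.

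Our method is to join the Gibbs measure to a product measure by a path, and to follow the path by local dynamics running for a bounded time. Several of its ingredients have antecedents.
\begin{itemize}
\item Carrying functional inequalities along a flow of measures is a familiar idea in continuous spaces; see Kim and Milman \cite{KM}. Flows with local generators appear in L\"uscher's trivializing maps \cite{Lu} and in quasi-adiabatic continuation \cite{HW}.
\item Building a sample on a random graph by adding constraints gradually goes back to Efthymiou \cite{Ef}; see also \cite{BGGSVY}.
\item As in \cite{MS}, we use the influence of the boundary of a block on its center only, and we control the block itself by cut-width, following \cite{BKMP}.
\end{itemize}
The main new point is that the flow need not be exact. We compute it on the tree, truncate it, and let the truncation error accumulate in a weak potential. This potential is then dealt with at the product end of the path, where it is harmless.

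\subsection{Our results}

Fix $d\ge3$. A \emph{spin system} consists of a finite set $\Omega$, weights $\lambda:\Omega\to(0,\infty)$ and a symmetric interaction $\psi:\Omega^2\to[0,\infty)$. Its Gibbs measure on a finite graph $G=(V,E)$ is
\[
P(\sigma)\propto\prod_{v\in V}\lambda(\sigma_v)\prod_{uv\in E}\psi(\sigma_u,\sigma_v).
\]
The system is \emph{permissive} if for all $s_1,\dots,s_d\in\Omega$ there is an $s$ with $\prod_i\psi(s,s_i)>0$. It is \emph{locally irreducible} if, on every graph of maximum degree $d$, any two configurations of positive weight which agree outside a set $B$ are joined by single-site changes in $B$ through configurations of positive weight. Both properties hold when $\psi>0$, for the hardcore model, and for colorings with $q\ge d+2$.

A permissive system has \emph{uniqueness} if, on the $d$-regular tree $\T$, the law of the root spin given the spins at distance $k$ converges as $k\to\infty$, uniformly in those spins. The Gibbs measure on $\T$ is then a reversible Markov chain indexed by the tree. Let $M$ be its transition matrix, and let $\theta$ be the largest modulus of an eigenvalue of $M$ on functions of mean zero. Uniqueness forces $(d-1)\theta\le1$ (see Section~\ref{s:tree}). We exclude equality and assume
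\begin{equation}\label{e:strict}
(d-1)\theta<1 .
\end{equation}
For the ferromagnetic Ising model in zero field, $\theta=\tanh\beta$.

\begin{theorem}\label{t:main}
Consider a permissive spin system which has uniqueness and satisfies \eqref{e:strict}. There are constants $g_0$ and $C$ such that the following hold on every $d$-regular graph with $n$ vertices and girth at least $g_0$.
\begin{itemize}
\item[(a)] If the system is locally irreducible, then for all $f\ge0$,
\begin{equation}\label{e:LSI}
\Ent_P f\le C\sum_{v\in V}P\big[\Var_v\sqrt f\,\big].
\end{equation}
The Gibbs sampler has mixing time at most $Cn\log n$, and its continuous time spectral gap is at least $1/C$.
\item[(b)] Without local irreducibility, the same conclusions hold for the sampler which resamples a uniformly chosen ball of radius $2d+1$.
\end{itemize}
For Potts models and colorings it suffices that the maximum degree is at most $d$.
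\end{theorem}

The order $n\log n$ is optimal for the Gibbs sampler of any nondegenerate system \cite{HS}.

\begin{theorem}\label{t:random}
Consider a system as in Theorem~\ref{t:main}, and let $G$ be a uniformly random $d$-regular graph, or $d$-regular bipartite graph, on $n$ vertices. For every $\delta>0$ there is a constant $C$ such that, for all large $n$, the conclusions of Theorem~\ref{t:main} hold with probability at least $1-\delta$.
\end{theorem}

The $q$-state Potts model has $\lambda\equiv1$, $\psi(s,s)=w$, and $\psi(s,s')=1$ for $s\ne s'$. Proper colorings are the case $w=0$. Let $w_u(q,d)>1$ be the uniqueness threshold of the ferromagnet on $\T$.

\begin{corollary}\label{c:models}
The Gibbs sampler mixes in $O(n\log n)$ steps on all graphs of maximum degree $d$ and sufficiently large girth, and on random regular graphs in the sense of Theorem~\ref{t:random}, for
\begin{itemize}
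\item[(i)] proper colorings with $q\ge d+2$;
\item[(ii)] the ferromagnetic Potts model with $1<w<w_u(q,d)$;
\item[(iii)] the antiferromagnetic Potts model with $\max\{0,1-q/d\}<w<1$.
\end{itemize}
For colorings with $q=d+1$ the same holds for the sampler of Theorem~\ref{t:main}(b).
\end{corollary}

\begin{proof}
Uniqueness is due to Jonasson \cite{Jon} for colorings with $q\ge d+1$. It holds by definition in (ii), and in (iii) it is the main result of the preprint of Wu, Xu and Yang \cite{WXY}. We have $\theta=|w-1|/(w+q-1)$. For $w<1$, condition \eqref{e:strict} reads $w>1-q/d$. In (ii) it holds because $(d-1)\theta\le1$ on $(1,w_u)$ and $\theta$ increases strictly with $w$.
\end{proof}

These ranges are sharp in the following senses. Colorings with $q=d+1$ have frozen states on every cover of $K_{d+1}$, and uniqueness fails for $q\le d$. For $w>w_u$ the sampler is exponentially slow on random regular graphs \cite{COG}. For even $q$ and $0\le w<1-q/d$, approximating the partition function on $d$-regular graphs is NP-hard \cite{GSV}.

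\subsection{Standard background}

\subsubsection{Gibbs sampling}
A step of the Gibbs sampler chooses a uniform vertex $v$ and resamples its spin given all the others. The mixing time is the number of steps needed to come within total variation distance $1/2e$ of $P$ from the worst configuration of positive weight. We write $P[f]$ for expectation and $\Ent_Pf=P[f\log f]-P[f]\log P[f]$. The symbols $E_B$, $\Var_B$ and $\Ent_B$ denote expectation, variance and entropy conditional on the coordinates outside $B$.

Inequality \eqref{e:LSI} implies the rest of Theorem~\ref{t:main}(a). Expanding it around $f=1$ bounds the spectral gap. Since $\Var_v\sqrt f\le\Ent_vf$, convexity gives
\[
\Ent_P\Big(\frac1n\sum_vE_vf\Big)\le\Ent_Pf-\frac1n\sum_vP[\Ent_vf]\le\Big(1-\frac1{Cn}\Big)\Ent_Pf .
\]
The initial relative entropy is $O(n)$, so Pinsker's inequality gives the mixing bound. The same argument applies to balls.

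For a set $A$ of vertices, $A^{+r}$ is the set of vertices within distance $r$ of $A$, and $B(v,r)=\{v\}^{+r}$. The letters $c,C$ denote positive constants which may change from line to line and never depend on the graph.

\subsubsection{Messages on the tree}\label{s:tree}
Let $uv$ be an edge of $\T$, and fix the spins at distance $k$ from $u$ on the side of $u$. The \emph{message} of depth $k$ from $u$ to $v$ is the partition function $m(s)$ of this branch, including the edge $uv$, when $\sigma_v=s$. It is defined up to a constant factor.

By permissiveness, $\max m/\min m\le C$ for $k\ge1$. If all $d$ branches at the root send the message $m$, the root spin has law proportional to $\lambda m^d$. Under uniqueness this law tends to a positive vector $\mu$. Hence the messages converge uniformly to $m_*=(\mu/\lambda)^{1/d}$, which is a fixed point of the tree recursion.

Replace $\lambda$ by $\mu$, and replace $\psi(s,s')$ by a constant multiple of $\psi(s,s')/(m_*(s)m_*(s'))$. This does not change $P$ on $d$-regular graphs. By the fixed point equation, we may thus assume from now on that
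\begin{equation}\label{e:norm}
\lambda=\mu,\qquad \sum_{s'}\psi(s,s')\mu(s')=1\quad\text{for all }s .
\end{equation}
Then $M(s,s')=\psi(s,s')\mu(s')$. We prove Theorem~\ref{t:main} for this normalized system on all graphs of maximum degree at most $d$. For Potts models and colorings $m_*$ is constant, so the normalization changes $P$ on no graph.

Scale messages so that $\mu[m]=1$. The recursion becomes
\[
F(m_1,\dots,m_{d-1})=\frac{M(\prod_im_i)}{\mu[\prod_im_i]} .
\]
Let $\M_k$ be the convex hull of the messages of depth $k$. The numerator and the denominator of $F$ are multilinear, so $F$ maps $\M_k^{d-1}$ into $\M_{k+1}$. By \eqref{e:norm} the constant $1$ lies in $\M_0$, and hence in every $\M_k$. Uniqueness says that $\M_k$ shrinks to $\{1\}$.

The map $m\mapsto F(m,\dots,m)$ has derivative $(d-1)M$ at $1$. It takes values in the affine space $\{M\phi:\mu[\phi]=1\}$, in which $\M_0$ is a neighborhood of $1$. If $(d-1)\theta>1$, the fixed point would be unstable, and $\M_k$ could not shrink to it. This is why uniqueness forces $(d-1)\theta\le1$.

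\subsection{A general theorem}

Let $\X$ and $V$ be finite sets. For $x\in\X^V$, let $x^{v,i}$ be $x$ with coordinate $v$ set to $i$, and put $\nabla_{v,i}f(x)=f(x^{v,i})-f(x)$. For $u\ne v$ define
\[
\delta_uf=\max_i\|\nabla_{u,i}f\|_\infty,\qquad\delta_{uv}f=\max_{i,j}\|\nabla_{u,i}\nabla_{v,j}f\|_\infty .
\]
For a function $\Psi$ and for a family of functions $g=(g_w)_{w\in V}$, let
\begin{align*}
[\Psi]&=\max_u\Big(\delta_u\Psi+\sum_{v\ne u}\delta_{uv}\Psi\Big),\\
\langle g\rangle&=\max_u\Big(\|g_u\|_\infty+\sum_v\delta_vg_u+\sum_w\delta_ug_w+\sum_w\sum_{v\ne u}\delta_{uv}g_w\Big).
\end{align*}
The product rule for differences gives $\langle gg'\rangle\le C\langle g\rangle\langle g'\rangle$. Finally, put
\[
\Gamma_vf(x)=\sum_{i,j}\Big(\sqrt{f(x^{v,i})}-\sqrt{f(x^{v,j})}\Big)^2 .
\]

\begin{theorem}\label{t:general}
Given $|\X|$ and $K,T\ge1$, there are $\eps>0$ and $C$ with the following property. Let $(\pi_t)_{0\le t\le T}$ be a piecewise $C^1$ path of strictly positive probability measures on $\X^V$, starting at a product measure $\pi_0$. Suppose that it satisfies:
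\begin{itemize}
\item \emph{Bounded dependence:} The conditional probabilities $p_{w,i}(x)=\pi_t(x_w=i\mid x_{V\setminus w})$ are at least $1/K$, and $\langle(p_{w,i})_w\rangle\le K$ for every $i$.
\item \emph{Local transport:} Except at finitely many times,
\[
\partial_t\log\pi_t=\sum_wg_w+\Psi,\qquad E_wg_w=0,\qquad\langle g\rangle\le K,
\]
where $E_w$ refers to $\pi_t$, and $g$ and $\Psi$ are piecewise continuous in $t$.
\item \emph{Small error:} $[\Psi]\le\eps$.
\end{itemize}
Then $\Ent_{\pi_T}f\le C\sum_v\pi_T[\Gamma_vf]$ for all $f\ge0$.
\end{theorem}

\subsection{Proofs sketch}

\subsubsection{Theorem~\ref{t:general}}
Tilting the conditional law at each site $w$ in proportion to $g_w$ gives dynamics with bounded rates. Run backwards along the path, they would carry $\pi_T$ to $\pi_0$ if $\Psi$ were zero. In general they carry $\pi_T$ to $e^\Phi\pi_0$, and a maximum principle shows that $[\Phi]=O(\eps)$. So the final measure is weakly dependent and satisfies a log-Sobolev inequality. Bounded rates acting for a bounded time change the log-Sobolev constant by at most a bounded factor.

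\subsubsection{Spatial mixing}
Our path switches vertices on gradually, so its derivative is a sum of local observables. On the tree we write a local observable $h$ as $(h-E_Wh)+E_Wh$, for a block $W$. Uniqueness and \eqref{e:strict} show that $E_Wh$ is a constant plus local observables of smaller total weight, and we iterate on these. Stopping after $N$ rounds leaves an error of order $2^{-N}$.

\subsubsection{Local mixing}
Each term $h-E_Wh$ is split into single-site terms by canonical paths, at a cost polynomial in $|W|$. The resulting constant $K$ does not depend on $N$. This fixes the order of choices: first $K$, then $\eps$, then $N$, and last the girth, which must make all blocks used in the $N$ rounds into trees.

\section{Proofs}

We first prove Theorem~\ref{t:general}. We then deduce Theorems~\ref{t:main} and~\ref{t:random} from Lemma~\ref{l:path}, whose proof occupies Sections~\ref{s:spatial} and~\ref{s:local}.

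\subsection{A gradient inequality}

Consider generators $\cL_s=\sum_{w,i}c_{w,i}\nabla_{w,i}$, with rates depending on $x$ and $s$, and probability measures $\rho_s$ such that
\begin{equation}\label{e:cons}
\frac d{ds}\rho_s[F]=-\rho_s[\cL_sF]\qquad\text{for every function }F .
\end{equation}
Assume that all rates, and all single-site conditional probabilities of $\rho_s$, lie in $[1/B,B]$. Put $\kappa_{vw}=\max_i\delta_vc_{w,i}$ for $v\ne w$, and let $\kappa$ bound the row and column sums of this matrix. Let $f_s>0$ solve $\partial_sf_s=\cL_sf_s$, and define
\[
J_v(x)=\sum_{i,j}\frac{(f_s(x^{v,i})-f_s(x^{v,j}))^2}{\sqrt{f_s(x^{v,i})f_s(x^{v,j})}},\qquad
I(s)=\sum_v\rho_s[\Gamma_vf_s],\qquad J(s)=\sum_v\rho_s[J_v].
\]

\begin{lemma}\label{l:gradient}
With $C$ depending only on $|\X|$ and $B$,
\begin{equation}\label{e:grad}
-\frac d{ds}\Ent_{\rho_s}f_s\le BJ,\qquad I'\le C(1+\kappa)I-\frac JB .
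\end{equation}
If $\rho_s=\rho$ is constant and $c_{w,i}(x)=\rho(x_w=i\mid x_{V\setminus w})$, then $I'\le(C\kappa-1)I-J/(2B)$.
\end{lemma}

\begin{proof}
By \eqref{e:cons}, $\rho_s[f_s]$ is constant, and the entropy decreases at rate
\[
\rho_s\Big[\sum_{w,i}c_{w,i}\Big(y'\log\frac{y'}y-y'+y\Big)\Big],\qquad y=f_s(x),\quad y'=f_s(x^{w,i}).
\]
The inner bracket is at most $(y'-y)\log(y'/y)\le(y'-y)^2/\sqrt{yy'}$. This proves the first bound.

The function $H(y,y')=(\sqrt y-\sqrt{y'})^2$ is convex, so
\begin{equation}\label{e:convex}
\nabla H(y,y')\cdot(z-y,z'-y')\le H(z,z')-H(y,y').
\end{equation}
Fix $v$ and $x$, and write $\Gamma_v$ for $\Gamma_vf_s$. Its derivative in $s$ is the sum, over $j$ and $k$, of the terms
\[
\nabla H(y,y')\cdot\big(\cL_sf_s(x^{v,j}),\cL_sf_s(x^{v,k})\big),\qquad y=f_s(x^{v,j}),\quad y'=f_s(x^{v,k}).
\]

Consider first the jumps at $w\ne v$. Split the rate $c_{w,i}(x^{v,j})$ into its minimum over $j$ and a remainder, which is at most $\kappa_{vw}$. By \eqref{e:convex}, the common parts contribute at most $\cL_s\Gamma_v(x)+C\sum_w\kappa_{vw}\Gamma_v(x)$. A remainder moves only one of the two configurations. By \eqref{e:convex} and the triangle inequality for $\sqrt H$, the remainders at $w$ contribute at most $C\kappa_{vw}\big(\Gamma_v(x)+\sum_j\Gamma_w(x^{v,j})\big)$.

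Next consider the jumps at $v$. The jumps $j\to k$ and $k\to j$ both have rate at least $1/B$, and
\[
\nabla H(y,y')\cdot(y'-y,y-y')=-\frac{(y-y')^2}{\sqrt{yy'}} .
\]
What is left of the jumps at $v$ contributes at most $C\Gamma_v$, by \eqref{e:convex}. So the total from $v$ is at most $C\Gamma_v-J_v/B$.

Now integrate and sum over $v$. By \eqref{e:cons}, the terms $\cL_s\Gamma_v$ cancel the derivative of the measure. Also $\rho_s[\Gamma_w(x^{v,j})]\le C\rho_s[\Gamma_w]$. This gives the second bound in \eqref{e:grad}.

In the last case, let $\bar y=E_vf_s(x)$. For $j\ne k$ the jumps at $v$ contribute
\[
\nabla H(y,y')\cdot(\bar y-y,\bar y-y')=-H(y,y')-\bar y\,\frac{H(y,y')}{\sqrt{yy'}} .
\]
Since $\bar y\ge(\sqrt y+\sqrt{y'})^2/(2B)$, the total from $v$ is at most $-\Gamma_v-J_v/(2B)$.
\end{proof}

\subsection{The error potential}

\begin{lemma}\label{l:potential}
Let $r_{w,i}\ge0$ and $\Psi$ be piecewise continuous in $s\in[0,T]$, with $\langle(r_{w,i})_w\rangle\le B$ for every $i$ and $[\Psi]\le\eps$. Suppose that $\Phi_0=0$ and
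\[
\partial_s\Phi=\sum_{w,i}r_{w,i}\big(e^{\nabla_{w,i}\Phi}-1\big)-\Psi .
\]
There is $C=C(|\X|,B,T)$ such that, if $C\eps\le1$, then $[\Phi_s]\le C\eps$ for all $s\le T$.
\end{lemma}

\begin{proof}
Write $D=[\Phi_s]$ and $D_{uv}=\delta_{uv}\Phi_s$, and consider times at which $D\le1$. Let $\Theta(r,y)=r(e^y-1)$. On $[0,B]\times[-D,D]$ we have $\partial_y\Theta\ge0$, $|\partial_r\Theta|\le2D$ and $\partial_r^2\Theta=0$, and the other second derivatives are bounded.

Fix $u\ne v$. Choose $x,j,k$ and a sign so that the operator $\mathcal D=\pm\nabla_{u,j}\nabla_{v,k}$ satisfies $\mathcal D\Phi(x)=D_{uv}$. Let $w\notin\{u,v\}$, and put $r=r_{w,i}$ and $y=\nabla_{w,i}\Phi$. Interpolate $(r,y)$ bilinearly between its values at the four configurations involved in $\mathcal D$, and integrate the mixed derivative of $\Theta$. This gives
\[
\mathcal D\Theta(r,y)(x)\le b\,\mathcal Dy(x)+C\big(D\,\delta_{uv}r+D_{vw}\,\delta_ur+D_{uw}\,\delta_vr+D_{uw}D_{vw}\big),
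\]
where $b\ge0$ is an average of $\partial_y\Theta$. Differences at distinct sites commute, and $x$ maximizes $\mathcal D\Phi$. Hence $\mathcal Dy(x)=\nabla_{w,i}\mathcal D\Phi(x)\le0$, and the first term can be dropped.

For $w=u$ we simply use $|\mathcal D\Theta|\le2\delta_v\Theta\le C(D\,\delta_vr_{u,i}+D_{uv})$, and symmetrically for $w=v$. Sum over $w$, $i$ and $v$. By the bound on $\langle r\rangle$, the upper right derivative of $\sum_vD_{uv}$ is at most $CD+\sum_v\delta_{uv}\Psi$.

The first differences are treated in the same way. At a maximum of $\pm\nabla_{u,j}\Phi$, a site $w\ne u$ contributes at most $2D\sum_i\delta_ur_{w,i}$, and the site $u$ contributes at most $CD$. Altogether $D'\le CD+\eps$ as long as $D\le1$. Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:general}}

Reverse time, and put $\varpi_s=\pi_{T-s}$. After changing the signs of $g$ and $\Psi$, we have $\partial_s\log\varpi_s=\sum_wg_w+\Psi$. The rates $r_{w,i}=(2K+g_w)p_{w,i}$ lie in $[1,3K]$ and satisfy $\langle(r_{w,i})_w\rangle\le C$. Consider the linear equation
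\begin{equation}\label{e:linear}
\partial_sh=\sum_{w,i}r_{w,i}\nabla_{w,i}h-\Psi h=\sum_w(2K+g_w)(E_wh-h)-\Psi h .
\end{equation}
It preserves positivity. Since $E_wg_w=0$, every solution satisfies
\[
\frac d{ds}\varpi_s[h_s]=\sum_w\varpi_s\big[(2K+g_w)E_wh_s-2Kh_s\big]=0 .
\]

Let $e^{\Phi_s}$ be the solution which equals $1$ at $s=0$. Then $\rho_s=e^{\Phi_s}\varpi_s$ is a probability measure, with $\rho_0=\pi_T$ and $\rho_T=e^{\Phi_T}\pi_0$. By Lemma~\ref{l:potential}, $[\Phi_s]\le C\eps\le1$ if $\eps$ is small.

Let $\cL_s$ have rates $c_{w,i}=r_{w,i}e^{\nabla_{w,i}\Phi_s}$. A function $f_s$ solves $\partial_sf_s=\cL_sf_s$ exactly when $e^{\Phi_s}f_s$ solves \eqref{e:linear}. So $\rho_s[f_s]$ is constant for every solution, whatever its starting time, and this is \eqref{e:cons}. Moreover
\[
\kappa_{vw}\le C\big(\max_i\delta_vr_{w,i}+\delta_{vw}\Phi_s\big).
\]
Thus Lemma~\ref{l:gradient} applies with $B,\kappa\le C$. Start from $f_0=f>0$. By \eqref{e:grad} and Gronwall's inequality,
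\[
I(T)+\int_0^TJ\,ds\le CI(0),\qquad\Ent_{\pi_T}f\le\Ent_{\rho_T}f_T+CI(0).
\]

It remains to bound $\Ent_{\rho_T}f_T$. As in the theory of weakly dependent measures (compare \cite{CMT}), we run the Gibbs sampler of $\rho_T$ from time $T$ on. Since $\pi_0$ is a product measure, its rates have $\kappa_{vw}\le C\delta_{vw}\Phi_T$, so $\kappa\le C\eps$. For small $\eps$ the last part of Lemma~\ref{l:gradient} gives $I'\le-cJ$. The entropy tends to zero, and therefore
\[
\Ent_{\rho_T}f_T\le C\int_T^\infty J\,ds\le CI(T)\le CI(0).
\]
This proves the theorem for $f>0$, and the case $f\ge0$ follows by continuity. \qed

\subsection{Proofs of Theorems~\ref{t:main} and~\ref{t:random}}\label{s:tables}

Theorem~\ref{t:general} concerns strictly positive measures, so we first encode the spins by variables which have no hard constraints.

Let $G$ have maximum degree at most $d$, and choose labels $\ell:V\to\{1,\dots,d+1\}$ which differ across every edge. Let $N^-(v)$ be the set of neighbors of $v$ with a smaller label. For $\eta\in\Omega^{N^-(v)}$ put
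\[
z_v(\eta)=\sum_s\mu(s)\prod_{u\in N^-(v)}\psi(s,\eta_u),\qquad
q_v(s\mid\eta)=\frac{\mu(s)\prod_{u\in N^-(v)}\psi(s,\eta_u)}{z_v(\eta)} .
\]
Permissiveness gives $c\le z_v\le C$.

A \emph{table} $x_v$ lists one spin $x_v(\eta)$ for each $\eta$. Let $\nu$ be the law under which all entries of all tables are independent, with $x_v(\eta)\sim q_v(\cdot\mid\eta)$. We discard tables of probability zero, and split atoms so that all tables take values in one set $\X$ of bounded size. Every value then has probability at least $c$.

The tables determine spins $\sigma=\Xi(x)$ through the rule $\sigma_v=x_v(\sigma_{N^-(v)})$, applied in increasing order of labels. We regard $z_v=z_v(\sigma_{N^-(v)})$ as a function of $x$. Both $\sigma_v$ and $z_v$ depend only on the tables in $B(v,d)$.

Under $\nu$ the spins have law $\prod_vq_v(\sigma_v\mid\sigma_{N^-(v)})$, while $P\propto\prod_vq_vz_v$. For $0\le t\le d+1$ define
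\begin{equation}\label{e:path}
\pi_t(x)\propto\nu(x)\prod_v(1-t_v+t_vz_v),\qquad t_v=\min\{1,\max\{0,t+1-\ell(v)\}\}.
\end{equation}
Then $\pi_0=\nu$, and $\Xi$ maps $\pi_{d+1}$ to $P$. The factors in \eqref{e:path} have bounded range and are bounded above and below, so the bounded dependence condition holds.

\begin{lemma}\label{l:path}
Under the hypotheses of Theorem~\ref{t:main} there is a constant $K$ with the following property. For every $\eps>0$ there is a $g_0$ such that, whenever $G$ has girth at least $g_0$, the path \eqref{e:path} satisfies the three conditions of Theorem~\ref{t:general} with parameters $K$ and $\eps$.
\end{lemma}

We now prove both theorems. Take $K$ from Lemma~\ref{l:path}, then $\eps$ from Theorem~\ref{t:general} with $T=d+1$, and then $g_0$ from Lemma~\ref{l:path}.

Suppose that $G$ has girth at least $g_0$ after a set $S$ of vertices is deleted. Label $G-S$ with $1,\dots,d+1$ and $S$ with $d+2,\dots,2d+2$, so that adjacent labels differ, and construct the tables as above. The measure proportional to $\nu\prod_{v\notin S}z_v$ is the product of the measure $\pi_{d+1}$ of $G-S$ and independent tables on $S$. By Theorem~\ref{t:general} and tensorization, it satisfies a log-Sobolev inequality with a bounded constant.

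The measure $\pi\propto\nu\prod_vz_v$ has density between $C^{-|S|}$ and $C^{|S|}$ with respect to that product. The Holley--Stroock perturbation principle \cite{HoS} therefore gives
\[
\Ent_Pf=\Ent_\pi(f\circ\Xi)\le C^{1+|S|}\sum_v\pi[\Gamma_v(f\circ\Xi)] .
\]
Changing $x_v$ changes $\Xi(x)$ only in the ball $B_v=B(v,2d+1)$. Given the spins outside $B_v$, every configuration of positive weight has conditional probability at least $c$. Hence
\[
\pi[\Gamma_v(f\circ\Xi)]\le CP\big[\Var_{B_v}\sqrt f\,\big].
\]
If the system is locally irreducible, any two such configurations are joined by a path of bounded length inside $B_v$. The right side is then at most $C\sum_{u\in B_v}P[\Var_u\sqrt f\,]$.

Taking $S=\emptyset$ proves Theorem~\ref{t:main}. In both models of random graphs, the expected number of cycles shorter than $g_0$ is bounded as $n\to\infty$ \cite{Wor}. Choosing one vertex from each such cycle and using Markov's inequality proves Theorem~\ref{t:random}. \qed

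\section{Spatial mixing}\label{s:spatial}

\subsection{Diluted trees}

Add a spin $\star$, which marks an absent vertex, and set $\psi(\star,\cdot)=\psi(\cdot,\star)=1$. Given $\bt=(t_v)$ with $t_v\in[0,1]$, the \emph{diluted model} has spins $\bar\sigma_v\in\Omega\cup\{\star\}$ and vertex weights $t_v\mu+(1-t_v)\delta_\star$.

In this section the graph is $\T$, with root $o$, and $E_W$ refers to the diluted model. By permissiveness, $E_W$ is defined for every finite $W$ and every assignment of spins outside $W$. We call $t_v$ and $\bar\sigma_v$ the \emph{variables at $v$}. All functions depend on finitely many variables and are continuous in $\bt$. Supremum norms are taken over $\bt$ as well as over the spins, so all bounds are uniform in $\bt$.

Scale the messages of the diluted model so that $m(\star)=1$. By \eqref{e:norm}, their restrictions to $\Omega$ satisfy $\mu[m]=1$. The message sent by $u$ is given in terms of the incoming ones by
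\begin{equation}\label{e:rec}
m=\frac{t_uM\Pi+1-t_u}{t_u\mu[\Pi]+1-t_u},\qquad\Pi=\prod_{i=1}^{d-1}m_i .
\end{equation}
This is a convex combination of $F(m_1,\dots,m_{d-1})$ and $1$. By induction, diluted messages of depth $k$ lie in $\M_k$. Thus they tend to $1$, uniformly in all variables.

\subsection{Decay of messages}

We need this convergence in a stronger norm. For $0<a\le1$ and a finite subtree $A$, define
\[
\|f\|_A=\inf\sum_{B\supseteq A}e^{a|B\setminus A|}\|f_B\|_\infty .
\]
The infimum is over finite decompositions $f=\sum_Bf_B$, where $B$ is a finite subtree and $f_B$ depends only on the variables in $B$. The following properties are immediate.
\begin{itemize}
\item $\|f\|_\infty\le\|f\|_A$ and $\|ff'\|_A\le\|f\|_A\|f'\|_A$.
\item $\|f\|_{A'}\le\|f\|_A$ if $A\subseteq A'$, and $\|f\|_{\{v\}}\le e^a\|f\|_{\{u\}}$ if $u$ and $v$ are adjacent.
\item $\|f\|_A\le e^{a|B|}\|f\|_\infty$ if $f$ depends only on the variables in a subtree $B\supseteq A$.
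\end{itemize}
In particular, Neumann series give $\|(1+f)^{-1}-1\|_A\le\|f\|_A/(1-\|f\|_A)$ whenever $\|f\|_A<1$.

\begin{lemma}\label{l:messages}
There are $a>0$ and $\alpha<1$ such that the depth $k$ message into any vertex $v$ satisfies $\|m(s)-1\|_{\{v\}}\le C\alpha^k$ for every $s$.
\end{lemma}

\begin{proof}
Let $(\phi_j)$ be an orthonormal basis of eigenvectors of $M$ for the functions of mean zero in $L^2(\mu)$. For a message $m$ of depth $k$ into $v$, put
\[
\xi_k=\max_j\big\|\mu[(m-1)\phi_j]\big\|_{\{v\}} .
\]
This is comparable to $\max_s\|m(s)-1\|_{\{v\}}$, with constants independent of $a$.

Expand \eqref{e:rec} in the norm $\|\cdot\|_{\{u\}}$, using $\mu[m_i-1]=0$ and $\|t_u\|_{\{u\}}\le1$. When the incoming messages have depth $k$ and $\xi_k$ is small, we find
\[
m-1=t_u\sum_iM(m_i-1)+O(\xi_k^2).
\]
So there are constants $\xi_*$ and $C_*$, independent of $a$, such that
\[
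\xi_{k+1}\le e^a\big((d-1)\theta+C_*\xi_k\big)\xi_k\qquad\text{whenever }\xi_k\le\xi_* .
\]

By \eqref{e:strict} we can decrease $\xi_*$ and choose $\alpha$ so that $(d-1)\theta+C_*\xi_*<\alpha<1$. Since $\M_k$ shrinks to $\{1\}$, there is a $k_0$ at which the quantity $\xi_{k_0}$, computed with supremum norms, is at most $\xi_*/2$. Messages of depth $k_0$ involve a bounded subtree. Hence we can choose $a$ so small that $\xi_{k_0}\le\xi_*$ and $e^a((d-1)\theta+C_*\xi_*)\le\alpha$. Then $\xi_{k+1}\le\alpha\xi_k$ for all $k\ge k_0$.
\end{proof}

We fix this value of $a$ from now on.

\subsection{Expanding a local observable}

\begin{lemma}\label{l:step}
Let $h$ depend only on the variables in a finite subtree $A$. There is an $R\le C\log(2|A|)$ such that, for $W=A^{+R}$,
\[
E_Wh=b+h',\qquad\|h'\|_A\le\tfrac14\|h\|_\infty,
\]
where $b$ depends only on $(t_v)_{v\in A}$.
\end{lemma}

\begin{proof}
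Let $\tau$ be a sample of the diluted model on $A$ with free boundary, and let $\mathbb E$ denote expectation over $\tau$. For each edge $e$ leaving $A$ at a vertex $v_e\in A$, let $m_e$ be the message of depth $R$ into $v_e$ along $e$. The corresponding branches are disjoint. With $Y=\prod_em_e(\tau_{v_e})-1$ and $b=\mathbb Eh(\tau)$, we therefore have
\[
E_Wh=\frac{\mathbb E[h(\tau)(1+Y)]}{1+\mathbb EY}=b+\frac{\mathbb E[(h(\tau)-b)Y]}{1+\mathbb EY}.
\]

Count $\tau$ among the variables in $A$. The law of $\tau$ depends only on $(t_v)_{v\in A}$, so $\mathbb E$ does not increase $\|\cdot\|_A$. Writing $m_e(\tau_{v_e})=\sum_s1_{\{\tau_{v_e}=s\}}m_e(s)$ and using Lemma~\ref{l:messages}, we get
\[
\|Y\|_A\le(1+C\alpha^R)^{d|A|}-1 .
\]
This is at most $1/9$ for some $R\le C\log(2|A|)$. The last fraction above then has norm at most $2\|h\|_\infty(1/9)/(1-1/9)=\|h\|_\infty/4$.
\end{proof}

We apply this to the observable
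\begin{equation}\label{e:obs}
h_o=\frac{\bar z_o-1}{1-t_o+t_o\bar z_o},\qquad\bar z_o=\sum_{s\in\Omega}\mu(s)\prod_{u\sim o}\psi(s,\bar\sigma_u),
\end{equation}
which is bounded by permissiveness.

\begin{lemma}\label{l:expansion}
For every $N\ge1$ there is an identity, with finite sums,
\begin{equation}\label{e:expansion}
h_o=b(\bt)+\sum_iG_i+\sum_jH_j .
\end{equation}
Here $G_i$ depends only on the variables in $W_i^{+1}$ and satisfies $E_{W_i}G_i=0$, and $H_j$ depends only on the variables in $A_j$. The sets $W_i$ and $A_j$ are finite subtrees containing $o$. For every $p\ge1$,
\[
\sum_i\|G_i\|_\infty|W_i|^p\le C_p,\qquad\sum_j\|H_j\|_\infty|A_j|^p\le C_p2^{-N},
\]
where $C_p$ does not depend on $N$.
\end{lemma}

\begin{proof}
Give a term $h$ supported on a subtree $A$ the weight $e^{a|A|}\|h\|_\infty$. Start with the single term $h_o$, supported on $B(o,1)$. In each round, treat every current term $(h,A)$ by Lemma~\ref{l:step}, writing
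\[
h=(h-E_Wh)+b+h'.
\]
Set aside $h-E_Wh$ as one of the $G_i$, and add $b$ to $b(\bt)$. Decompose $h'$ into finitely many terms supported on subtrees $B\supseteq A$, with total weight at most $\frac12e^{a|A|}\|h\|_\infty$. These are terms for the next round.

After $k$ rounds the current terms have total weight at most $C2^{-k}$. Those remaining after $N$ rounds are the $H_j$. A term which is set aside has norm at most $2\|h\|_\infty$, and $|W|\le|A|d^{R+1}\le(2|A|)^C$. Every power of $|A|$ is bounded by a constant times $e^{a|A|}$, so both estimates follow.
\end{proof}

\section{Local mixing}\label{s:local}

We return to the graph $G$ and the path \eqref{e:path}. Attach infinite trees to the vertices of degree less than $d$, to obtain a $d$-regular graph $G'$ of the same girth. The new vertices carry no tables and have $t_v=0$. Neighborhoods are now taken in $G'$.

\subsection{A cut-width bound}

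\begin{lemma}\label{l:flow}
Let $W$ be a finite subtree of $G'$, with $|W|\ge2$, such that $W^{+2d}$ induces a tree. Let $g:\X^V\to\mathbb R$ satisfy $\pi_t[g\mid x_{V\setminus W}]=0$. Then
\[
g=\sum_{w\in W\cap V}g_w,\qquad E_wg_w=0,\qquad\|g_w\|_\infty\le|W|^C\|g\|_\infty .
\]
Each $g_w$ depends only on the tables on which $g$ depends and those in $W^{+2d}$. It is continuous in $t$ if $g$ is.
\end{lemma}

\begin{proof}
Order $W$ by listing a centroid first, followed by the components of its complement one after another, each ordered recursively. At most $d\log_2|W|$ edges of $W$ cross any cut of this order.

A factor of \eqref{e:path} depends on the tables in a ball of radius $d$, and the intersection of this ball with $W$ is connected. So if the factor involves both sides of a cut, its ball contains a crossing edge. Hence at most $C\log|W|$ factors straddle any cut.

Fix the tables outside $W$, and let $Q$ be the conditional law of those inside. Let $w_1,w_2,\dots$ be the vertices of $W\cap V$ in our order. Let $\gamma_k(x,y)$ agree with $y$ at $w_1,\dots,w_k$ and with $x$ elsewhere. Define $g_{w_k}$ by the identity of signed measures
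\[
g_{w_k}Q=\sum_{x,y}Q(x)Q(y)g(x)\big(\delta_{\gamma_{k-1}(x,y)}-\delta_{\gamma_k(x,y)}\big),
\]
where $\delta$ here denotes a point mass. The sum over $k$ telescopes to $gQ$, because $Q[g]=0$. The two configurations in each term differ only at $w_k$, so $E_{w_k}g_{w_k}=0$.

The map $(x,y)\mapsto(\gamma_k(x,y),\gamma_k(y,x))$ is a bijection. It changes $Q(x)Q(y)$ only through the straddling factors, and so by a factor of at most $|W|^C$. Therefore
\[
\sum_{x,y:\,\gamma_k(x,y)=z}Q(x)Q(y)\le|W|^CQ(z),
\]
which gives the bound on $g_{w_k}$. The last two assertions are clear from the formula.
\end{proof}

\subsection{Proof of Lemma~\ref{l:path}}

Fix $N$, to be chosen at the end, and take the expansion \eqref{e:expansion}. Choose $L$ so that $B(o,L)$ contains all the variables involved, together with the sets $W_i^{+(2d+1)}$ and $A_j^{+(2d+1)}$. Let $g_0=2L+2$. Then every ball of radius $L$ in $G'$ induces a tree.

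Fix a label $k$ and a time $t\in(k-1,k)$. Let $V_<$ be the set of vertices with label less than $k$. By \eqref{e:path},
\begin{equation}\label{e:deriv}
\partial_t\log\pi_t=\text{const}+\sum_{\ell(v)=k}h_v,\qquad h_v=\frac{z_v-1}{1-t_v+t_vz_v}.
\end{equation}

\paragraph{Transferring the expansion to $G$.}
Let $\bar P$ be the diluted model on $G'$ with the parameters $t_v$ of \eqref{e:path}. Under $\bar P$, no vertex of $V_<$ is absent, while all new vertices and all vertices with label larger than $k$ are absent. The vertices of label $k$ form an independent set, and summing out such a vertex $v$ gives the factor $1-t_v+t_vz_v$. So the spins on $V_<$ have the same law under $\bar P$ as under $\pi_t$. Moreover, $h_v$ is the observable \eqref{e:obs} centered at $v$.

For $v$ of label $k$, let $\iota$ be any isomorphism of $B(o,L)$ onto $B(v,L)$, and use it to copy \eqref{e:expansion} to $G'$. Take conditional expectations under $\bar P$ given the spins $\sigma_{V_<}$. We obtain
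\begin{equation}\label{e:copied}
h_v=\text{const}+\sum_iG_{v,\iota,i}+\sum_jH_{v,\iota,j},
\end{equation}
where all terms are functions of $\sigma_{V_<}$, continuous in $t$, and their supremum norms have not increased.

Given $\sigma_{V_<}$, the spins of label $k$ are independent, and each depends only on its neighbors. So the conditioning enlarges supports by distance at most $1$. As functions of the tables, $G_{v,\iota,i}$ is thus supported in $\iota(W_i^{+(d+2)})$, and $H_{v,\iota,j}$ in $\iota(A_j^{+(d+1)})$.

\paragraph{Passing to single sites.}
Write $W=\iota(W_i)$. Since $E_{W_i}G_i=0$, the function $G_{v,\iota,i}$ has mean zero given $\sigma_{V_<\setminus W}$.

The density of $\pi_t$ with respect to $\nu$ is a function of $\sigma_{V_<}$. Hence, given $\sigma_{V_<}$, the tables are independent under $\pi_t$. The law of $x_u$ depends only on $\sigma_u$ and $\sigma_{N^-(u)}$ if $u\in V_<$, and it does not depend on the spins otherwise. It follows that, given $\sigma_{V_<\setminus W}$, the tables outside $W^{+1}$ are independent of $\sigma_{V_<\cap W}$. Therefore
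\[
\pi_t\big[G_{v,\iota,i}\mid x_{V\setminus W^{+1}}\big]=0 .
\]

Apply Lemma~\ref{l:flow} to the subtree $W^{+1}$, and put $S_i=W_i^{+(2d+1)}$. The lemma splits $G_{v,\iota,i}$ into terms indexed by vertices $w\in\iota(S_i)$. The term with index $w$ is annihilated by $E_w$, is supported in $\iota(S_i)$, and has norm at most $|S_i|^C\|G_i\|_\infty$.

Now average \eqref{e:copied} over $\iota$ and sum over $v$. Let $g_w$ be the total of the terms with index $w$. Let $\Psi$ be the total of the terms $H_{v,\iota,j}$ and of all constants, including the one in \eqref{e:deriv}. Then
\[
\partial_t\log\pi_t=\sum_wg_w+\Psi,\qquad E_wg_w=0 .
\]

\paragraph{Bounding the norms.}
Let $y$ be at distance $r\le L$ from $o$. For a uniformly random isomorphism $\iota_v$ onto $B(v,L)$, the image $\iota_v(y)$ is uniform on the sphere of radius $r$ around $v$. All spheres of this radius in $G'$ have the same size. So for every vertex $u$ and every $S\subseteq B(o,L)$,
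\begin{equation}\label{e:transport}
\sum_{v\in V}\Pr\big(u\in\iota_v(S)\big)\le|S| .
\end{equation}

A copy of $G_i$ contributes to the sums defining $\langle g\rangle$ at a vertex $u$ only if $u\in\iota(S_i)$. In that case its contribution is at most $C|S_i|^{C+2}\|G_i\|_\infty$. Likewise, a copy of $H_j$ contributes to $[\Psi]$ at $u$ only if $u\in\iota(A_j^{+(d+1)})$, and then at most $C|A_j|\|H_j\|_\infty$. By \eqref{e:transport} and Lemma~\ref{l:expansion},
\[
\langle g\rangle\le C\sum_i|S_i|^{C+3}\|G_i\|_\infty\le K,\qquad
[\Psi]\le C\sum_j|A_j|^2\|H_j\|_\infty\le C2^{-N},
\]
with $K$ and $C$ independent of $N$. Enlarge $K$ so that it also covers the bounded dependence condition. Given $\eps$, choose $N$ with $C2^{-N}\le\eps$. \qed

\section{Conclusion}

The two hypotheses on the tree play separate roles, both in Lemma~\ref{l:messages}. Uniqueness brings all messages close to the fixed point at one finite depth, and \eqref{e:strict} makes them contract from there on. The graph enters only through the absence of short cycles. The required girth depends on the spin system, and we have made no attempt to optimize it.

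\subsection{Open problems}

Theorem~\ref{t:general} makes no assumption on the girth. It would be interesting to verify its conditions for colorings with $q\ge d+2$ on all graphs of maximum degree $d$, which would prove the coloring conjecture for bounded degrees.

We do not treat the borderline case $(d-1)\theta=1$, where for the Ising model the mixing time is no longer of order $n\log n$. We also leave open the analogue for $G(n,d/n)$. There, uniqueness on the Galton--Watson tree together with $d\theta<1$ should give mixing time $n^{1+o(1)}$ for Potts models, as it does for the Ising model \cite{MS}. Our supremum norms are not suited to unbounded degrees.

\end{document}
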